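\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=25mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\ze}{\mathbb Z}
\newcommand{\re}{\mathbb R}
\newcommand{\esp}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\DD}{\mathbb D}
\newcommand{\bS}{\mathbb S}

\title[The Sasamoto-Spohn model beyond weak asymmetry]{Scaling of the Sasamoto-Spohn model out of equilibrium and beyond weak asymmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We run the Sasamoto-Spohn model on the whole line for times of order $n$, from deterministic initial data, with a coupling $\gamma$ such that $\gamma^2\log n\to0$. Its height converges to the KPZ equation if $\gamma^4n$ has a finite positive limit, and to the KPZ fixed point if $\gamma^4n\to\infty$. In the second case, solutions driven by the same noise converge jointly to the directed landscape. The proof combines a comparison of generators that is uniform in time with the convexity of the discrete nonlinearity.
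\end{abstract}

\maketitle

\section{Model and results}

This note deals with the lattice version of the stochastic Burgers equation
\[
du_j=\tfrac12\Delta u_j\,dt+\gamma(w_j-w_{j-1})\,dt+d\xi_j-d\xi_{j-1},\qquad
w_j=\tfrac13(u_j^2+u_ju_{j+1}+u_{j+1}^2),
\]
known as the Sasamoto-Spohn model \cite{KS,SS}. Here $j\in\ze$, $\gamma>0$, and the $\xi_j$ are independent standard Brownian motions. Jara and Moreno Flores \cite{JMF} started the system from its Gaussian invariant measure, took $\gamma=n^{-1/4}$, and obtained the stationary stochastic Burgers equation on the time scale $n$. We remove the equilibrium assumption and treat all couplings from $n^{-1/4}$ up to $o((\log n)^{-1/2})$. In other words, we follow the model up to times $\exp(o(\gamma^{-2}))$ instead of $O(\gamma^{-4})$.

We work with the height function, $u_j=h_j-h_{j-1}$, centered by its equilibrium velocity:
\begin{equation}\label{eq:h}
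dh_j=\big[\tfrac12(u_{j+1}-u_j)+\gamma(w_j-\tfrac23)\big]dt+d\xi_j .
\end{equation}
Let $\gamma=\gamma_n$ and put $\sigma=(\gamma n)^{1/3}$ and $b_n=2\gamma\sigma=2(\gamma^4n)^{1/3}$. Our standing assumption is
\begin{equation}\label{eq:range}
b_n\to b\in(0,\infty],\qquad \gamma^2\log n\to0 .
\end{equation}
A lattice profile $h$ is identified with the function $f(x)=\sigma^{-1}h_{2\sigma^2x}$, interpolated linearly. We write $\fh^{(n)}_{s,t}f$ for the profile at time $nt$ of the solution of \eqref{eq:h} started from $f$ at time $ns$. A sequence of profiles $f_n$ is \emph{admissible} if, for some $C_0$ and all large $n$,
\begin{equation}\label{eq:adm}
f_n(x)\le C_0(1+|x|),\qquad |h_j-h_{j-1}|\le\frac1{10\gamma}+\frac{|j|^{1/8}}n .
\end{equation}

For $b<\infty$, the limit is the Cole-Hopf solution of the KPZ equation
\[
\partial_t\fh=\tfrac1{4b}\partial_x^2\fh+\tfrac14(\partial_x\fh)^2+b^{-1/2}\mathscr W,
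\]
where $\mathscr W$ is a space-time white noise. Precisely, $\fh^b_{s,t}f=b^{-1}\log Z_t+b^2(t-s)/12$, where $\partial_tZ=\frac1{4b}\partial_x^2Z+\sqrt b\,Z\mathscr W$ and $Z_s=e^{bf}$. For $b=\infty$, the limit is the KPZ fixed point \cite{MQR}, realized through the directed landscape $\cL$ \cite{DOV}:
\[
\fh^\infty_{s,t}f(x)=\sup_y\{f(y)+\cL(y,s;x,t)\}.
\]

\begin{theorem}\label{thm:1}
Assume \eqref{eq:range}. Let $f_n$ be admissible and converge locally uniformly to a continuous function $f$. Then, for all $t_1,\dots,t_m>0$, the vector $(\fh^{(n)}_{0,t_i}f_n)_{i\le m}$ converges in distribution in $C(\re)^m$ to $(\fh^b_{0,t_i}f)_{i\le m}$.
\end{theorem}

When $b=\infty$ we can treat singular data, and several solutions at once. Let $f:\re\to[-\infty,\infty)$ be upper semicontinuous and not identically $-\infty$. We say that $f_n\to f$ \emph{in hypograph} if $\limsup f_n(x_n)\le f(x)$ whenever $x_n\to x$, and if for each $x$ some sequence $x_n\to x$ has $f_n(x_n)\to f(x)$. We also ask that, for every $K$,
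\begin{equation}\label{eq:osc}
\max\{|h_i-h_j|:\ |i-j|\le\gamma^{-2},\ |i|\le K\sigma^2\}=o(\sigma).
\end{equation}
For $b=\infty$ this holds automatically in the setting of Theorem \ref{thm:1}. It also holds for bounded increments as soon as $\gamma^7n\to\infty$.

\begin{theorem}\label{thm:2}
Assume \eqref{eq:range} with $b=\infty$. For $i\le m$, let $0\le s_i<t_i$, and let $f^i_n$ be admissible, satisfy \eqref{eq:osc} and converge in hypograph to $f^i$. Drive all solutions by the same noise. Then
\[
\big(\fh^{(n)}_{s_i,t_i}f_n^i\big)_{i\le m}\longrightarrow
\Big(\sup_y\{f^i(y)+\cL(y,s_i;\cdot,t_i)\}\Big)_{i\le m}
\]
in distribution in $C(\re)^m$, with a single directed landscape $\cL$.
\end{theorem}

For example, take $\gamma=n^{-\alpha}$ with any $0<\alpha<1/4$, or $\gamma=1/\log n$. If $h_j(0)=-\gamma|j|$, then $h_0(n)/(\gamma n)^{1/3}$ converges to the GUE Tracy-Widom law. If $h(0)\equiv0$, it converges to $4^{-1/3}$ times a GOE Tracy-Widom variable.

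By Skorokhod's representation, both theorems extend to random data independent of the noise, provided $C_0$ is tight and the bound on the increments holds with probability tending to one. This covers equilibrium. The choice $\gamma=n^{-1/4}$ then gives the limit of \cite{JMF}, now for the height itself and locally uniformly in space. We do not address tightness in the time variable.

The statement one would like in the end is Theorem \ref{thm:2} with $\gamma$ fixed, and we do not prove it. The model preserves order only while its slopes stay below a multiple of $1/\gamma$. The condition $\gamma^2\log n\to0$ is what keeps them there.

The earlier convergence theorems for this model that we know of concern the regime $b<\infty$. Besides \cite{JMF}, general initial data on the torus were treated in \cite{GP17,CM}. On the line, and in the same regime, Yang \cite{Y25} derived the KPZ equation out of equilibrium for a class of lattice SPDEs. Beyond weak asymmetry, there are Tracy-Widom limits for polymers at intermediate disorder \cite{KQ,R}, and convergence to the KPZ fixed point for ASEP and the six-vertex model \cite{ACH} and for perturbations of TASEP from randomized data \cite{QS}.

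The idea of comparing two stationary dynamics over long times through their Dirichlet forms is that of Quastel and Sarkar \cite{QS}. We implement it with the KPZ equation as the reference, seen as an energy solution \cite{GJ,GuJ,GP18}. A commutator estimate and an algebraic identity make the error $O(\gamma\sqrt{\log n})$ on the whole time interval. We then trap deterministic data between conditioned random walks, as in \cite{QS,Y20}, and use stationary solutions with different slopes as barriers, as in \cite{BCS}. What lets us do this on the whole line is that a soft maximum of solutions of \eqref{eq:h} is a supersolution.

Section \ref{sec:kpz} collects the facts we use about the limits. Section \ref{sec:gen} studies the generator, and Section \ref{sec:comp} compares it with that of the KPZ equation. Section \ref{sec:mono} contains the monotonicity estimates, and Section \ref{sec:conv} the proofs of the theorems. The dynamics is constructed in the appendix.

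\vspace{2ex}

\noindent\textsc{Notations:} We fix $T$ larger than all the macroscopic times considered, take $n$ large, and put $N=n^5$. Constants $C$ do not depend on $n$. Unless stated otherwise, $\rho$ is a slope with $|\rho|\le\sqrt{\log n}$. We write $y_j=u_j-u_{j+1}$ and $\nabla q_j=q_{j+1}-q_j$. For a family of random variables, $\|q\|^2=\sum_j\esp|q_j|^2$. For $R>0$ we set $f^R(x)=\sup_y\{f(y)-R|x-y|\}$.

\section{The KPZ equation and the directed landscape}\label{sec:kpz}

\subsection{The limiting evolutions}
The Green function of the stochastic heat equation has Gaussian decay \cite{AJRS}, and $\cL$ has parabolic decay \cite[Corollary 10.7]{DOV}. This has two standard consequences.
\begin{itemize}
\item[(C1)] Let $g_k\to f$ locally uniformly, all these functions being continuous with a common linear upper bound. Then $\fh^b_{s,t}g_k\to\fh^b_{s,t}f$ locally uniformly, almost surely.
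\item[(C2)] Let $f\not\equiv-\infty$ be upper semicontinuous with a linear upper bound. Then $\fh^\infty_{s,t}f$ is continuous, and $\fh^\infty_{s,t}f^R\downarrow\fh^\infty_{s,t}f$ as $R\to\infty$.
\end{itemize}
We rely on the following two theorems. For the first, see also \cite{QS,V}.

\begin{theorem}[\cite{W}]\label{thm:wu}
Let $f$ be continuous with $f(x)\le C(1+|x|)$, and let $t>0$. As $b\to\infty$, $\fh^b_{0,t}f\to\fh^\infty_{0,t}f$ in distribution in $C(\re)$.
\end{theorem}

Let $\mathrm{NW}$ be the set of functions that take rational values on a finite nonempty set of rationals and equal $-\infty$ elsewhere.

\begin{theorem}[{\cite[Theorem 1.3 and Remark 1.4]{DZ}}]\label{thm:dz}
Let $\cK_{s,t}$ be random maps from $\mathrm{NW}$ to upper semicontinuous functions, indexed by $s\le t$ in a countable dense subset of an open interval. Suppose that, for $f,g\in\mathrm{NW}$:
\begin{enumerate}
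\item $\cK_{s,t}f$ has the law of $\fh^\infty_{s,t}f$, with $\cK_{s,s}f=f$;
\item the maps associated with disjoint time intervals are independent;
\item for $s\le r<t$, $g\le\cK_{s,r}f$ implies $\cK_{r,t}g\le\cK_{s,t}f$;
\item $\cK_{s,t}(f+c)=\cK_{s,t}f+c$ for rational $c$.
\end{enumerate}
Then there is a directed landscape for which, almost surely, $\cK_{s,t}f=\fh^\infty_{s,t}f$ for all $s<t$ and $f\in\mathrm{NW}$.
\end{theorem}

\subsection{The stationary equation}
In microscopic units, let
\[
H_t=\frac1{2\gamma}\log Z_t+\frac{\gamma^3t}3,\qquad dZ=\tfrac12\partial_x^2Z\,dt+2\gamma Z\,dW,
\]
where $W$ is a cylindrical Wiener process and $H_0$ is a two-sided Brownian motion with drift $\rho$. Formally, $dH=[\frac12\partial_x^2H+\gamma(\partial_xH)^2]dt+dW$. The rescaled function $\sigma^{-1}H_{nt}(2\sigma^2x)$ evolves according to $\fh^{b_n}$. We have
\begin{equation}\label{eq:bqs}
\esp\big(H_t(0)-H_0(0)-\gamma\rho^2t\big)^2\le C\big(\gamma^{-2}+(\gamma t)^{2/3}+\gamma|\rho|t\big).
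\end{equation}
Indeed, for $\rho=0$ the increment is centered \cite[Theorem 2.10]{GP18}. For large $\gamma^4t$ the bound is then the variance estimate of \cite{BQS}, rescaled. A shorter increment is the difference of two long ones. Finally, a drift $\rho$ is added by the Galilean transformation $H_t(x)\mapsto H_t(x+2\gamma\rho t)+\rho x+\gamma\rho^2t$.

Let $H^N$ be the solution obtained by extending $W$ and $\partial_xH_0$ periodically from $[-N/2,N/2]$.

\begin{lemma}\label{lem:per}
For $t\le Tn$ and $|x|\le n$, $\pr(|H^N_t(x)-H_t(x)|>n^{-5})\le Cn^{-6}$.
\end{lemma}

\begin{proof}
The solution killed at $\pm N/2$ is the same for $Z$ and $Z^N$. The second moment of each remainder is an expectation over two Brownian paths that both leave $(-N/2,N/2)$. They are weighted by the initial data and by the exponential of $4\gamma^2$ times the local time of their difference at $0$, or on $N\ze$. These weights have second moments at most $e^{Cn}$. By Cauchy-Schwarz, $\esp|Z^N_t(x)-Z_t(x)|^2\le e^{Cn-N^2/(Cn)}$. On the other hand, \eqref{eq:bqs} gives $\esp H_t(x)^2\le Cn^3$, so $Z_t(x)\ge e^{-n^5}$ outside an event of probability $Cn^{-7}$.
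\end{proof}

We consider $H^N$ modulo a constant $\Lambda$, and add to it an independent constant that is uniform on $[0,\Lambda)$. The resulting process is stationary, and $U=\partial_xH^N_t$ is a periodic white noise with mean $\rho$. For a smooth cylinder function $F$, let $\DD F\in L^2(\re/N\ze)$ be its gradient with respect to periodic perturbations of the profile. Then $\esp\langle\DD F,\eta\rangle=\esp[F\langle U,\eta'\rangle]$. Define $\bS$ by $\esp[\phi\,\bS F]=-\frac12\esp\langle\DD\phi,\DD F\rangle$, and put $Q^\delta=(U*\varrho_\delta)^2-\|\varrho_\delta\|_2^2$ for a mollifier $\varrho_\delta$.

By \cite[Sections 2.2, 2.3 and 3]{GP18}, $H^N$ is an energy solution. Its drift is the limit of $\gamma\int Q^\delta ds$, which converges in time H\"older norms of any order below $3/4$ once tested in space. Its time reversal solves the same equation with $-\gamma$. This gives the It\^o formula
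\begin{equation}\label{eq:ito}
F_t(H^N_t)-F_0(H^N_0)=\int_0^t\langle\DD F_s,dW_s\rangle
+\lim_{\delta\to0}\int_0^t\big(\partial_sF_s+\bS F_s+\gamma\langle Q^\delta,\DD F_s\rangle\big)ds,
\end{equation}
with a limit in probability. It also gives the Kipnis-Varadhan inequality
\begin{equation}\label{eq:kv}
\esp\Big|\int_0^tV_s(H_s^N)\,ds\Big|^2\le C\int_0^t\|V_s\|_{-1}^2ds,\qquad
\|V\|_{-1}=\sup_\phi\frac{|\esp[V\phi]|}{(\esp\|\DD\phi\|_2^2+t^{-1}\esp|\phi|^2)^{1/2}},
\end{equation}
where $\phi$ runs over smooth cylinder functions and $C$ is universal. To obtain \eqref{eq:kv}, write $V_s=(t^{-1}-\bS)F_s$. Then $-2\int\bS F_s\,ds$ is the sum of a forward and a backward martingale, and Cauchy-Schwarz handles $t^{-1}F_s$.

Our setting reduces to that of \cite{GP18} by scaling and by a Galilean transformation, given the conserved mass of $U$. The additive constant causes no difficulty in the time reversal, because it is uniform and its noise is independent of $U$.

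\section{Generator and invariant measure}\label{sec:gen}

In this section and the next, the noise and the increments in \eqref{eq:h} are $N$-periodic. The state is $(h_0,u)\in\re/\Lambda\ze\times\re^{\ze_N}$. Under the measure $\mu$, $h_0$ is uniform and the $u_j$ are Gaussian with mean $\rho$ and variance one, all independent.

Let $D_j$ be the derivative that raises all the $h_{j+kN}$, $k\in\ze$. Its adjoint in $L^2(\mu)$ is $D_j^*=y_j-D_j$. The generator is
\[
L=S+\gamma\sum_j(w_j-\tfrac23)D_j,\qquad S=-\tfrac12\sum_jD_j^*D_j .
\]
The terms $D_j^*(w_j-\frac23)=\frac13(u_j^3-u_{j+1}^3)-y_j$ add up to zero. Hence $L-S$ is antisymmetric and $\mu$ is invariant. We denote the semigroup by $P_t$.

An \emph{observable} is a smooth complex function $g$ with $|g|\le1$, whose derivatives grow at most exponentially in $|u|$, and such that $g(h+c)=e^{i\theta c}g(h)$ for some $\theta\in\re$. When $\theta\ne0$ we take $\Lambda=2\pi/|\theta|$.

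Since $\sum_ju_j(w_j-w_{j-1})=0$, the process $(1+|u|^2)^{1/2}$ has a drift bounded above and a bounded diffusion coefficient. Thus $\esp\exp(\lambda\sup_{s\le t}|u(s)|)\le C_{\lambda,t,N}e^{\lambda|u(0)|}$. The derivatives of the flow grow at most exponentially in $\sup_s|u(s)|$, so $P_t$ maps observables to observables. This justifies the computations below.

\begin{lemma}\label{lem:boch}
Let $g$ be an observable, $q_j(s)=D_jP_sg$ and $\cV=\int_0^t\|q(s)\|^2ds$. Then $\cV=\esp|g(h(t))-P_tg(h(0))|^2\le1$, and
\[
\|q(t)\|^2+\int_0^t\big(\|\nabla q\|^2+\tfrac12\|Dq\|^2\big)ds\le\|Dg\|^2+C\gamma^2\cV,
\]
where $\|Dq\|^2=\sum_{j,k}\esp|D_kq_j|^2$.
\end{lemma}

\begin{proof}
The formula for $\cV$ is It\^o's isometry. Let $\cF_k$ be the drift of $h_k$. Its nonzero derivatives are
\[
D_{k+1}\cF_k=\tfrac12+\tfrac\gamma3(u_k+2u_{k+1}),\quad
D_{k-1}\cF_k=\tfrac12-\tfrac\gamma3(2u_k+u_{k+1}),\quad
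D_k\cF_k=-1+\tfrac\gamma3y_k .
\]
From $\partial_sq_j=Lq_j+\sum_k(D_j\cF_k)q_k$ we get
\[
\frac d{ds}\|q\|^2=-\|Dq\|^2-\|\nabla q\|^2+\frac{2\gamma}3\sum_k\esp\big[y_k|q_k|^2+(y_k+y_{k+1})\operatorname{Re}(\bar q_kq_{k+1})\big].
\]
The slopes enter only through their differences. Integration by parts, $\esp[y_kF]=\esp[D_kF]$, bounds the last term by $C\gamma\|q\|\|Dq\|\le\frac12\|Dq\|^2+C\gamma^2\|q\|^2$.
\end{proof}

Fix a large universal integer $r_0$ and put $e_j=1+\sum_{|k-j|\le r_0}u_k^2$.

\begin{lemma}\label{lem:weight}
If $G$ is an observable and $q=DG$, then
\[
\sum_j\esp[e_j|q_j|^2]\le C\log n\,\|q\|^2+n^{-10}(1+\|q\|^2+\|Dq\|^2).
\]
\end{lemma}

\begin{proof}
Cutting off $e_j$ smoothly, we can write $e_j\le C\log n+\Theta_j$, where $\Theta_j\ge0$ and the $L^2(\mu)$ norms of $\Theta_j$, $y_j\Theta_j$ and $D_j\Theta_j$ are at most $n^{-20}$. Since $|G|\le1$,
\[
\esp[\Theta_j|q_j|^2]=\esp\big[\bar G\,D_j^*(\Theta_jq_j)\big]\le n^{-20}\big(2\|q\|+\|Dq\|\big).
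\]
It remains to sum over the $N$ sites.
\end{proof}

The next lemma shows that the difference of two discretizations of $u^2$, both conserving $\sum u_j^2$, is the divergence of a local antisymmetric matrix.

\begin{lemma}\label{lem:alg}
Let $V_j(u)$, $j\in\ze$, be the translates of a quadratic form in finitely many variables. Assume that $V_j$ vanishes on constants and that $\sum_jy_jV_j=0$ for finitely supported $u$. Then $V_j=\sum_ka_{jk}y_k$, where the $a_{jk}$ are translation covariant linear forms of finite range and $a_{jk}=-a_{kj}$.
\end{lemma}

\begin{proof}
Let $v(z_1,z_2)$ be the symmetric bilinear form of $V_0$ evaluated on the sequences $(z_1^j)$ and $(z_2^j)$. We work in the ring of Laurent polynomials in $z_1,z_2$. Put $z_3=(z_1z_2)^{-1}$, $\zeta_i=1-z_i$, $v_3=v(z_1,z_2)$, and define $v_1,v_2$ cyclically. The assumptions read $v(1,1)=0$ and $\sum_i\zeta_iv_i=0$.

The first gives $v_3=A_{31}\zeta_1+A_{32}\zeta_2$ for some $A_{31},A_{32}$. The second then becomes
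\[
\zeta_1(v_1+\zeta_3A_{31})=-\zeta_2(v_2+\zeta_3A_{32}).
\]
As $\zeta_1$ and $\zeta_2$ are coprime, both sides equal $\zeta_1\zeta_2A_{12}$ for some $A_{12}$. Completing $A$ to an antisymmetric matrix, we have $v_i=\sum_kA_{ik}\zeta_k$ for $i=1,2,3$.

These equations are invariant under simultaneous permutation of the indices and the variables. By averaging, we may take $A$ invariant too. Then $A_{31}$ is $A_{32}$ with $z_1,z_2$ exchanged, and $A_{32}$ is odd under the exchange of $z_2,z_3$.

Write $2A_{32}=\sum\alpha_{m,l}z_2^mz_1^l$ and $a_{jk}=\sum_l\alpha_{k-j,l}u_{j+l}$. The equation for $v_3$ says that $V_j=\sum_ka_{jk}y_k$. Oddness says that $\alpha_{m,l}=-\alpha_{-m,l-m}$, which is $a_{jk}=-a_{kj}$.
\end{proof}

\section{Comparison with the KPZ equation}\label{sec:comp}

\subsection{Projection on the lattice}
Let $\psi\in C_c^4(\re)$ be a Daubechies scaling function \cite{D}. Its translates $\psi_j=\psi(\cdot-j)$ are orthonormal, $\sum_j\psi_j=1$, and $\sum_jj\psi_j(x)-x$ is constant. The functions
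\[
\chi_j=\sum_{k>j}\psi_k',\qquad \eta_j(x)=\int_{x-1}^x\psi_j
\]
have compact support and satisfy
\[
\chi_{j-1}-\chi_j=\psi_j',\quad \eta_j'=\psi_j-\psi_{j+1},\quad
\int\chi_j=1,\quad\sum_j\chi_j=\sum_j\eta_j=1,\quad\langle\chi_j,\eta_k\rangle=\delta_{jk}.
\]
We use the same letters for their periodizations.

Define $h=\Pi H$ by $h_j=\langle H,\chi_j\rangle$. Then $u_j=\langle U,\psi_j\rangle$, so $\Pi H^N_t$ has law $\mu$. We have $\DD(G\circ\Pi)=\sum_jq_j\chi_j$ with $q=DG$. Moreover, the derivative in the direction $\eta_k$ acts on functions of $h$ as $D_k$, and $y_k=\langle U,\eta_k'\rangle$.

\begin{lemma}\label{lem:gen}
Let $G$ be an observable, $q=DG$, and
\[
V^\delta=\bS(G\circ\Pi)+\gamma\sum_jq_j\langle Q^\delta,\chi_j\rangle-(LG)\circ\Pi .
\]
Then $V^\delta$ converges in the norm $\|\cdot\|_{-1}$ as $\delta\to0$, and
\[
\lim_{\delta\to0}\|V^\delta\|_{-1}^2\le C\|\nabla q\|^2+C\gamma^2\sum_j\esp[e_j|q_j|^2].
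\]
\end{lemma}

\begin{proof}
The computation that defines the drift in \cite{GP18} shows that $\langle Q^\delta,\chi_j\rangle$ is Cauchy in $\|\cdot\|_{-1}$. Thus $\langle Q^\delta-Q^{\delta'},\chi_j\rangle=(t^{-1}-\bS)F$, where $F$ is a polynomial of degree two, and $F$ and $\DD F$ tend to zero in $L^2$. By hypercontractivity they do so in $L^4$. Since
\[
\esp[\phi q_j(t^{-1}-\bS)F]=t^{-1}\esp[\phi q_jF]+\tfrac12\esp\langle\DD(\phi q_j),\DD F\rangle,
\]
$V^\delta$ is Cauchy as well. It now suffices to bound $\lim_\delta\esp[\phi V^\delta]$ for a fixed smooth cylinder function $\phi$. We write it as a sum of three terms, each of the form $\esp\langle\DD\phi,J\rangle$, and bound $\esp\|J\|_2^2$.

\emph{Symmetric part.} By integration by parts,
\[
\esp\big[\phi\,(\bS(G\circ\Pi)-(SG)\circ\Pi)\big]=\tfrac12\esp\Big\langle\DD\phi,\sum_jq_j(\eta_j-\chi_j)\Big\rangle .
\]
Because $\sum_j(\eta_j-\chi_j)=0$, at the point $x$ we may replace $q_j$ by $q_j-q_{\lfloor x\rfloor}$. Hence $\esp\|J\|_2^2\le C\|\nabla q\|^2$.

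\emph{Small scales.} Write $U=v+z$, with $v=\sum_ku_k\psi_k$. The centered Gaussian field $z$ is independent of $h$. Put
\[
\kappa(\cdot,x')={\bf 1}_{(x',\infty)}-\sum_j\langle{\bf 1}_{(x',\infty)},\chi_j\rangle\eta_j .
\]
This kernel is bounded, and it vanishes unless its two arguments are within a bounded distance. For periodic $a$, the function $\kappa a=\int\kappa(\cdot,x')a(x')dx'$ is periodic. It satisfies $\Pi\kappa a=0$ and $(\kappa a)'=a-\sum_k\langle a,\psi_k\rangle\psi_k$. So the derivative in the direction $\kappa a$ annihilates functions of $h$, and
\[
\esp[F\langle z,a\rangle]=\esp\langle\DD F,\kappa a\rangle .
\]
In the limit $\delta\to0$, tested against cylinder functions, $Q^\delta$ splits as $(v^2-\operatorname{Var}v)+2vz+{:}z^2{:}$, the last term being a Wick square. Integrating by parts one factor $z$, the last two terms contribute
\[
\gamma\sum_j\esp\big[q_j\big\langle\DD\phi,\kappa((2v+z)\chi_j)\big\rangle\big].
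\]
The function $\kappa((2v+z)\chi_j)$ is supported within a bounded distance of $j$. At each point its second moment, given $h$, is at most $Ce_j$. Hence $\esp\|J\|_2^2\le C\gamma^2\sum_j\esp[e_j|q_j|^2]$.

\emph{Lattice scale.} What remains is $\gamma\sum_jq_j(V_j-\esp V_j)$, with $V_j=\langle v^2,\chi_j\rangle-w_j$. The constants match because both currents have mean $\rho^2$ after renormalization. The quadratic form $V_j$ vanishes on constants. For finitely supported $u$ we have $\sum_jy_j\chi_j=-v'$ and $\sum_jy_jw_j=0$, so $\sum_jy_jV_j=-\int v^2v'=0$. By Lemma \ref{lem:alg}, $V_j-\esp V_j=\sum_kD_k^*a_{jk}$. Therefore
\[
\sum_j\esp[\phi q_j(V_j-\esp V_j)]=\sum_{j,k}\esp\big[a_{jk}q_j\langle\DD\phi,\eta_k\rangle\big]+\sum_{j,k}\esp[\phi\,a_{jk}D_kD_jG].
\]
The last sum vanishes by antisymmetry. We are left with $J=\gamma\sum_{j,k}a_{jk}q_j\eta_k$, which obeys the same bound as in the previous step.
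\end{proof}

\begin{proposition}\label{prop:comp}
Let $g$ be an observable, $t\le Tn$, and let $\cV$ be as in Lemma \ref{lem:boch}. Then
\[
g(\Pi H^N_t)=P_tg(\Pi H^N_0)+\mathcal M+\mathcal R,
\]
where $\mathcal M$ is a stochastic integral over $[0,t]$ with $\esp|\mathcal M|^2\ge\cV$, and
\[
\esp|\mathcal R|^2\le C\big(\cV\,\gamma^2\log n+\|Dg\|^2+n^{-6}\big).
\]
\end{proposition}

\begin{proof}
Apply \eqref{eq:ito} to $F_s=(P_{t-s}g)\circ\Pi$. The drift is the function $V^\delta$ associated with $G=P_{t-s}g$, and its convergence in Lemma \ref{lem:gen} is uniform in $s$. The bound on $\mathcal R$ follows from \eqref{eq:kv}, Fatou's lemma and Lemmas \ref{lem:gen}, \ref{lem:weight} and \ref{lem:boch}.

For the martingale, note that $\sum_k\bar q_k\eta_k$ is a local average of $\sum_k\bar q_k\psi_k$, so its squared norm is at most $\sum_k|q_k|^2$. Pairing it with $\sum_jq_j\chi_j$ gives $\|\sum_jq_j\chi_j\|_2^2\ge\sum_j|q_j|^2$.
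\end{proof}

\subsection{Stationary solutions}
Let $X$ be a walk with $X_0=0$ and $N$-periodic standard Gaussian increments, independent of the noise. Let $X^n$ be its rescaling. We denote by $B^\rho$ the periodic solution of \eqref{eq:h} with $B^\rho_j(0)=X_j+\rho j$.

\begin{cor}\label{cor:tail}
Let $t\le Tn$, $M\ge2$ and $\gamma^{-2}+(\gamma t)^{2/3}+\gamma|\rho|t\le\ell\le N/2$. Then
\[
\pr\Big(\max_{|j|\le\ell}|B_j^\rho(t)-\rho j-\gamma\rho^2t|>M\sqrt\ell\Big)\le C(M^{-2}+n^{-6}).
\]
\end{cor}

\begin{proof}
Take $g=e^{i\theta h_0}$ and $g_*=e^{i\theta\gamma\rho^2t}g$. Put
\[
d(\theta)=\esp|g(h(t))-g_*(h(0))|^2=\cV+\|P_tg-g_*\|^2 .
\]
By Proposition \ref{prop:comp} and the orthogonality of $\mathcal M$ to the initial condition,
\[
d(\theta)\le\esp|\mathcal M+(P_tg-g_*)(\Pi H_0^N)|^2\le2\esp|g(\Pi H_t^N)-g_*(\Pi H^N_0)|^2+2\esp|\mathcal R|^2 .
\]
The second moment of $(\Pi H^N_t)_0-H^N_t(0)$ is at most $C\log n$. So \eqref{eq:bqs} and Lemma \ref{lem:per} bound the first term on the right by $C(\theta^2\ell+n^{-6})$. Since $\cV\le d(\theta)$ and $\gamma^2\log n\to0$, the term $C\cV\gamma^2\log n$ can be absorbed on the left. Thus $d(\theta)\le C(\theta^2\ell+n^{-6})$.

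For $\Xi=B^\rho_0(t)-\gamma\rho^2t$ we have $d(\theta)=2(1-\esp\cos\theta\Xi)$, and so $\pr(|\Xi|>2/a)\le\frac1a\int_0^ad(\theta)d\theta$. This proves the bound at $j=0$. The other sites follow from Kolmogorov's inequality, since $B^\rho(t)-B^\rho_0(t)$ is a Gaussian walk with drift $\rho$.
\end{proof}

\begin{cor}\label{cor:eq}
Let $t_1,\dots,t_m>0$, with $m=1$ if $b=\infty$. The profile $X^n$ and the rescaled profiles $B^0(nt_i)$ converge jointly in distribution in $C(\re)^{m+1}$ to $\beta$ and $(\fh^b_{0,t_i}\beta)_i$. Here $\beta$ is a two-sided Brownian motion of variance $2$, independent of the evolution.
\end{cor}

\begin{proof}
Order the times and put $t_0=0$. For $0\le k\le m$, let $g_k=\exp(i\sum_la_{kl}h_{j_{kl}}/\sigma)$, with finitely many fixed coefficients and sites $j_{kl}=O(\sigma^2)$. Then $\|Dg_k\|^2\le C\sigma^{-2}\le C\gamma^2$. Define $G_m=g_m$ and $G_k=g_kP_{n(t_{k+1}-t_k)}G_{k+1}$. By Lemma \ref{lem:boch}, these observables satisfy $\|DG_k\|^2\le C\gamma^2$.

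Apply Proposition \ref{prop:comp} on each time interval. The modulus of $\mathcal R$ does not depend on the additive constant of the profile, so the law of that constant is irrelevant. We find that the expectations of $\prod_kg_k$ for the lattice model and for $\Pi H^N$ differ by $O(\gamma\sqrt{\log n})$.

By Lemma \ref{lem:per}, the finite-dimensional distributions are asymptotically those of $\beta$ and $\fh^{b_n}_{0,t_i}\beta$. For $b<\infty$ these converge by scaling and continuity of the paths of the KPZ equation. For $b=\infty$ they converge by Theorem \ref{thm:wu}, applied conditionally on $\beta$. Tightness in space holds because each profile has the increments of a Gaussian walk.
\end{proof}

\section{Monotonicity}\label{sec:mono}

\subsection{A monotone flow}
The drift in \eqref{eq:h} is $\cF(h_{j+1}-h_j,h_{j-1}-h_j)$, where
\[
\cF(a,c)=\tfrac12(a+c)+\tfrac\gamma3(a^2-ac+c^2)-\tfrac{2\gamma}3 .
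\]
On the square $|a|,|c|\le1/(2\gamma)$, both partial derivatives of $\cF$ lie in $[0,1]$. Modify $\cF$ outside the square by truncating $a$ and $c$ at $\pm1/(2\gamma)$, and drive the modified equation by the $N$-periodic noise. This defines a flow on all profiles with bounded increments, periodic or not. We denote its rescaled version by $\Phi_{s,t}$. Inequalities between rescaled profiles are understood at lattice points.

The modified drift is Lipschitz and nondecreasing in both arguments. So the comparison principle holds for the heights, and also for the increments. The flow commutes with the addition of constants, and $\Phi_{s,t}$ depends only on the noise in $[ns,nt]$.

For a stationary periodic solution with $|\rho|\le1/\gamma$, It\^o's formula and Doob's inequality give $\esp\sup_{t\le1}e^{(u_j(t)-\rho)^2/8}\le C$. A union bound and \eqref{eq:range} yield
\begin{equation}\label{eq:sup}
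\pr\Big(\sup_{t\le Tn}\max_j|u_j(t)-\rho|>\frac1{16\gamma}\Big)\le CNn\,e^{-1/(C\gamma^2)}\le n^{-10}.
\end{equation}
Let $u^\pm$ be such solutions with $\rho=\pm1/(4\gamma)$. Let $\Omega_n$ be the event that both stay within $1/(16\gamma)$ of their means.

A profile is \emph{tame} at time $s$ if its increments lie between $u^-(s)$ and $u^+(s)$. On $\Omega_n$, every profile with increments bounded by $1/(8\gamma)$ is tame. By the comparison principle, a tame profile stays tame. Its increments then remain in the square, so it solves the unmodified equation.

By \eqref{eq:sup}, the solutions $B^\rho$ with $|\rho|\le\sqrt{\log n}$ are tame outside an event of probability $Cn^{-10}$. So is an admissible profile once it is continued as a constant beyond $|j|=N/2$, and we make this modification from now on. By Lemma \ref{lem:dyn} in the appendix, it is enough to prove the theorems with $\Phi_{s,t}$ in place of $\fh^{(n)}_{s,t}$.

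For microscopic heights, put
\[
a\oplus c=\frac3\gamma\log\big(e^{\gamma a/3}+e^{\gamma c/3}\big).
\]
In rescaled units this is $\frac6{b_n}\log(e^{b_na/6}+e^{b_nc/6})$.

\begin{lemma}\label{lem:soft}
On $\Omega_n$, let $g^1,\dots,g^k$ be tame at time $ns$, and let $f\le g^1\oplus\dots\oplus g^k$. Then $\Phi_{s,t}f\le\Phi_{s,t}g^1\oplus\dots\oplus\Phi_{s,t}g^k$.
\end{lemma}

\begin{proof}
Put $\vartheta=\gamma/3$. On the square,
\[
\nabla^2\cF=\vartheta\begin{pmatrix}2&-1\\-1&2\end{pmatrix}\ge\vartheta\,\mathrm{Id}\ge\vartheta\operatorname{diag}(\partial_a\cF,\partial_c\cF).
\]
This says that $\cF$ is a convex function of $(e^{\vartheta a},e^{\vartheta c})$.

Let $h^i$ be the solutions started from the $g^i$, and let $m=h^1\oplus\dots\oplus h^k$. At a site $j$, the weights $p_i=e^{\vartheta(h^i_j-m_j)}$ add up to one, and
\[
e^{\vartheta(m_{j\pm1}-m_j)}=\sum_ip_ie^{\vartheta(h^i_{j\pm1}-h^i_j)} .
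\]
In particular, the increments of $m$ lie in the square. All the solutions share the same noise, so $m_j-\xi_j$ is differentiable in time. By Jensen's inequality,
\[
\frac d{dt}(m_j-\xi_j)=\sum_ip_i\cF(h^i_{j+1}-h^i_j,h^i_{j-1}-h^i_j)\ge\cF(m_{j+1}-m_j,m_{j-1}-m_j).
\]
Hence $m$ is a supersolution, and the comparison principle applies.
\end{proof}

\subsection{Localization}
We first show that a part of the initial profile that is low, or far away, has no influence.

\begin{lemma}\label{lem:loc}
Fix $s<t$ and $A,K>0$. There is a tight sequence of random variables $Y_n$, depending only on the noise and on an auxiliary walk, with the following property. Outside an event of vanishing probability, for all $M\in\re$, all $f$, and all $g$ tame at time $ns$,
\[
f\le\max\{g,\,A|x|-M\}\quad\Longrightarrow\quad \Phi_{s,t}f\le\Phi_{s,t}g\oplus(Y_n-M)\ \text{ on }[-K,K].
\]
\end{lemma}

\begin{proof}
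Let $\widetilde X^n$ be an independent copy of $X^n$, and put $g^\pm(x)=\widetilde X^n(x)\pm(A+1)x$. The variables $Y_n'=\sup_x(-\widetilde X^n(x)-|x|)$ are tight. Indeed, this is standard within one period. Beyond it, the unscaled walk has average slope $O(N^{-1/2})=o(1/\sigma)$.

We have $A|x|\le Y_n'+g^+\oplus g^-$. By Lemma \ref{lem:soft}, the claim holds with
\[
Y_n=Y_n'+\max_{[-K,K]}\big(\Phi_{s,t}g^+\oplus\Phi_{s,t}g^-\big).
\]
Tightness follows from Corollary \ref{cor:tail} with $\rho=\pm(A+1)/(2\sigma)$ and $\ell=C\sigma^2$.
\end{proof}

\subsection{Spreading of a peak}
To handle singular data, we need to know that a narrow peak widens without losing much height. The next lemma is stated in microscopic units.

\begin{lemma}\label{lem:plateau}
Let $\ell\ge\gamma^{-2}$, $128<M\le\gamma^{-1}\sqrt{\log n}$ and $\tau=\ell^{3/2}/(\gamma M)$, with $\ell\le n$ and $s+\tau\le Tn$. Outside an event of probability $C(M^{-2}+n^{-6})$, the following holds for every solution $h$ that is tame at time $s$, and for every $c$. If $h_j(s)\ge c$ for $|j|\le\ell$, then $h_j(s+\tau)\ge c-3M\sqrt\ell$ for $|j|\le2\ell$.
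\end{lemma}

\begin{proof}
Take $s=c=0$ and put $\lambda=M/(4\sqrt\ell)$, so that $\gamma\lambda\tau=\ell/4$. Consider the nine solutions $B^{k\lambda}$, $|k|\le4$, built from the same walk $X$. By Corollary \ref{cor:tail}, outside an event of the stated probability they are tame and satisfy
\[
|B^\rho_j(t)-\rho j-\gamma\rho^2t|\le M\sqrt\ell/64\qquad\text{for }|j|\le2\ell,\ t\in\{0,\tau\}.
\]
Given $|j|\le2\ell$, choose $\rho\in\{\pm\lambda,\pm3\lambda\}$ with $|j+2\gamma\rho\tau|\le\ell/2$. At time zero, on all of $\ze$,
\[
B^\rho\le\max\big\{h+M\sqrt\ell,\ B^{\rho+\lambda}-\lambda\ell,\ B^{\rho-\lambda}-\lambda\ell\big\}.
\]
The first term dominates $B^\rho$ on $[-\ell,\ell]$, and the other two do so on the two remaining half-lines. By Lemma \ref{lem:soft}, the inequality persists at time $\tau$ up to an error $3\gamma^{-1}\log3\le4\sqrt\ell$. But
\[
B_j^{\rho\pm\lambda}(\tau)-\lambda\ell-B_j^\rho(\tau)\le\lambda|j+2\gamma\rho\tau|+\gamma\lambda^2\tau-\lambda\ell+\frac{M\sqrt\ell}{32}\le-\frac{M\sqrt\ell}{32}<-4\sqrt\ell .
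\]
So the maximum is attained by the first term, and $h_j(\tau)\ge B_j^\rho(\tau)-(M+4)\sqrt\ell\ge-3M\sqrt\ell$.
\end{proof}

\begin{cor}\label{cor:peak}
Let $b=\infty$, and let $f_n\to f$ be as in Theorem \ref{thm:2}. Let $x_1,\dots,x_k$ be points where $f$ is finite, and let $\eta>0$. There are $r,\varepsilon\in(0,\eta)$ such that, for large $n$, with probability at least $1-\eta$,
\[
\Phi_{s,s+\varepsilon}f_n\ge f(x_i)-\eta\quad\text{on }[x_i-r,x_i+r],\qquad i\le k.
\]
\end{cor}

\begin{proof}
By hypograph convergence and \eqref{eq:osc}, $f_n\ge f(x_i)-o(1)$ within $2\gamma^{-2}$ sites of a lattice point that converges to $x_i$. Put $\ell_p=2^{-p}\cdot2\sigma^2r$, and let $p_*$ be such that $\gamma^{-2}\le\ell_{p_*}<2\gamma^{-2}$. Note that $p_*\le C\log n$.

Apply Lemma \ref{lem:plateau} around that point, successively for $p=p_*,\dots,0$, with $M_p=M(p+1)$ for $p\ge1$. The step $p$ lasts $(2r)^{3/2}2^{-3p/2}n/M_p$. We can therefore choose $M_0\in[M/2,M]$ so that the total duration is $\varepsilon n$, with $\varepsilon=2(2r)^{3/2}/M$.

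The total loss of height is $3\sum_pM_p\sqrt{\ell_p}\le CM\sqrt r\,\sigma$. The probability of a failure is at most $CkM^{-2}+o(1)$. Take $M$ large, and then $r$ small.
\end{proof}

\section{Convergence}\label{sec:conv}

\subsection{Continuous initial data}\label{sec:cont}
We prove Theorem \ref{thm:1} for $b<\infty$, and for $b=\infty$ with $m=1$. The remaining case is contained in Theorem \ref{thm:2}. Subtracting a constant, we assume that $f(0)=0$.

For $k\ge1$, let $\pr_k$ be the probability measure whose density with respect to $\pr$ is proportional to
\[
\Big(1-k\sup_{|x|\le k}|X^n(x)-f(x)|\Big)_+ .
\]
This is a bounded continuous function of $X^n$, and its expectation has a positive limit. So events of vanishing probability remain such under $\pr_k$. The laws of $\Phi_{0,t}f_n$ and of the variables $Y_n$ of Lemma \ref{lem:loc} are unchanged.

By Corollary \ref{cor:eq}, under $\pr_k$ the vector $(\Phi_{0,t_i}X^n)_i$ converges in distribution to $(\fh^b_{0,t_i}\beta^k)_i$. Here $\beta^k$ is within $1/k$ of $f$ on $[-k,k]$, and has Brownian increments outside this interval. Put $C_1=C_0+2$. With $\pr_k$-probability tending to one as $n\to\infty$ and then $k\to\infty$, we have $X^n\le C_1(1+|x|)$ on the whole line. The same holds for $\beta^k$. By (C1),
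\begin{equation}\label{eq:betak}
(\fh^b_{0,t_i}\beta^k)_i\to(\fh^b_{0,t_i}f)_i\quad\text{in distribution as }k\to\infty .
\end{equation}

On that event, and for large $n$,
\[
f_n\le\max\{X^n+2/k,\ (C_1+1)|x|+C_1-k\},
\]
and the same holds with $f_n$ and $X^n$ exchanged. For $t=t_i$, Lemma \ref{lem:loc} gives, on any fixed compact set,
\begin{align*}
\Phi_{0,t}f_n&\le(\Phi_{0,t}X^n+2/k)\oplus(Y_n+C_1-k),\\
\Phi_{0,t}X^n&\le(\Phi_{0,t}f_n+2/k)\oplus(Y_n+C_1-k).
\end{align*}
In the iterated limit, $Y_n-k\to-\infty$ in probability, while $\Phi_{0,t}X^n$ remains bounded in probability by \eqref{eq:betak}. Since $b_n$ is bounded away from zero, the two inequalities force $\Phi_{0,t}f_n-\Phi_{0,t}X^n\to0$ in probability, uniformly on compact sets. Together with \eqref{eq:betak}, this proves the claim.

\subsection{The directed landscape}\label{sec:dl}
From now on $b=\infty$. The restriction of a Lipschitz function to the lattice is then admissible. We prove Theorem \ref{thm:2} for Lipschitz data $f^i$ that do not depend on $n$. After a shift of time, we may assume that the $s_i$ and $t_i$ belong to a countable dense subset $\mathsf T$ of $(0,T)$.

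Let $\mathcal G$ consist of the $f^i$ and of the functions $f^R$, with $f\in\mathrm{NW}$ and $R\in\mathbb N$. By Section \ref{sec:cont}, each sequence $\Phi_{s,t}g$, $g\in\mathcal G$, is tight. Pass to a subsequence along which they all converge jointly, for $s<t$ in $\mathsf T$, to limits $\widehat\cK_{s,t}g$. We include in this convergence the countably many sequences $Y_n$ given by Lemma \ref{lem:loc} with $A=1$ and $K\in\mathbb N$. Define
\[
\cK_{s,t}f=\inf_R\widehat\cK_{s,t}f^R\quad(s<t),\qquad \cK_{s,s}f=f,\qquad f\in\mathrm{NW}.
\]
We check the hypotheses of Theorem \ref{thm:dz}. The first follows from Section \ref{sec:cont} and (C2). The second and the fourth are inherited from $\Phi$, and so is the third when $s=r$.

Let $s<r<t$, and suppose that $g\le\cK_{s,r}f$. Fix $R$ and $\eta>0$. The function $\widehat\cK_{s,r}f^R$ is continuous and lies above $g$. So there is $\delta>0$ such that it exceeds $g(x)-\eta$ within distance $2\delta$ of each point $x$ where $g$ is finite. Using Skorokhod's representation, for large $n$ and every $R'$,
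\[
g^{R'}-2\eta\le\max\{\Phi_{s,r}f^R,\ \max g-R'\delta\}.
\]
Apply Lemma \ref{lem:loc} on $[r,t]$. As $b_n\to\infty$, the operation $\oplus$ becomes a maximum, and we obtain on $[-K,K]$
\[
\widehat\cK_{r,t}g^{R'}-2\eta\le\max\{\widehat\cK_{s,t}f^R,\ Y+\max g-R'\delta\},
\]
where $Y$ is finite. Letting $R'\to\infty$, $\eta\to0$ and $R\to\infty$, we get $\cK_{r,t}g\le\cK_{s,t}f$.

Theorem \ref{thm:dz} now provides a directed landscape with $\cK_{s,t}=\fh^\infty_{s,t}$ on $\mathrm{NW}$. Let $g\in\mathcal G$. If $f\in\mathrm{NW}$ and $f\le g$, then $f^R\le g$ for large $R$, so $\widehat\cK_{s,t}g\ge\fh^\infty_{s,t}f$. Taking the supremum over such $f$ gives $\widehat\cK_{s,t}g\ge\fh^\infty_{s,t}g$. The two sides have the same law, hence they are equal almost surely. This identifies every subsequential limit.

\subsection{Upper semicontinuous initial data}
Let $f_n\to f$ be one of the sequences in Theorem \ref{thm:2}, with times $s<t$. Fix a compact set and a small $\eta>0$. We trap $\Phi_{s,t}f_n$ between two solutions with Lipschitz data.

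Let $R>C_0$. For each $k$ and all large $n$, hypograph convergence gives $f_n\le f^R+\eta$ on $[-k,k]$. Hence
\[
f_n\le\max\{f^R+\eta,\ (C_0+1)|x|+C_0-k\}.
\]
By Lemma \ref{lem:loc} with $k$ large, $\Phi_{s,t}f_n\le\Phi_{s,t}f^R+2\eta$ on the compact set, with probability tending to one. By (C2) and Dini's theorem, $\fh^\infty_{s,t}f^R\to\fh^\infty_{s,t}f$ locally uniformly as $R\to\infty$.

For the lower bound, take $x_1,\dots,x_k$, $r$ and $\varepsilon$ as in Corollary \ref{cor:peak}. Put
\[
g(x)=\max_i\{f(x_i)-\eta-R|x-x_i|\}.
\]
On the event of that corollary, $g\le\max\{\Phi_{s,s+\varepsilon}f_n,\ \max_if(x_i)-Rr\}$. Moreover, $\Phi_{s+\varepsilon,t}g$ converges to
\begin{equation}\label{eq:low}
\fh^\infty_{s+\varepsilon,t}g\ge\max_i\{f(x_i)+\cL(x_i,s+\varepsilon;\cdot,t)\}-\eta,
\end{equation}
and this lower bound does not depend on $R$. For large $R$, Lemma \ref{lem:loc} therefore gives $\Phi_{s,t}f_n\ge\Phi_{s+\varepsilon,t}g-\eta$ on the compact set, with probability at least $1-2\eta$ for large $n$.

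Choose the $x_i$ as the first $k$ terms of a sequence for which the points $(x_i,f(x_i))$ are dense in the finite part of the graph of $f$. Let $\eta\to0$ and then $k\to\infty$. By the continuity of $\cL$ and Dini's theorem, the right side of \eqref{eq:low} converges to $\fh^\infty_{s,t}f$ locally uniformly.

By Section \ref{sec:dl}, the upper and lower bounds for all the sequences $f^i_n$ converge jointly, with a single landscape. Their limits can be made arbitrarily close to $\fh^\infty_{s_i,t_i}f^i$ in probability. This proves Theorem \ref{thm:2}, and with it the remaining case of Theorem \ref{thm:1}. \qed

\appendix

\section{Construction of the dynamics}

As in \cite{JMF}, the dynamics on $\ze$ is a limit of periodic systems. Out of equilibrium, we control these by a local energy estimate. Let $\gamma\le1$ and $|u_j(0)|\le A+|j|^{1/8}$. Let $h^m$ be the solution of \eqref{eq:h} whose noise and initial increments are extended periodically from $(-m/2,m/2]$, with $h_0^m(0)=h_0(0)$.

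\begin{lemma}\label{lem:dyn}
There is a universal $R_0$ such that the following holds for $R\ge\max\{R_0,A^8,t^4\}$.
\begin{enumerate}
\item If $m>2R+2$, then with probability at least $1-e^{-R}$,
\begin{equation}\label{eq:apriori}
\sup_{s\le t}\max_{|j|\le R}|u^m_j(s)|\le2R^{2/3}.
\end{equation}
\item Suppose that two solutions of \eqref{eq:h} have the same noise and initial data on $|j|\le R$, and that both obey the bound \eqref{eq:apriori}. Then their heights differ by at most $e^{-R}$ on $|j|\le R/2$, up to time $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\omega_j=(1+|j|/R)^{-2}$ and $E=\sum_{-m/2<j\le m/2}\omega_j(u^m_j)^2$. Then $E(0)\le CR^{5/4}$. All around the circle, $|\nabla\omega_j|\le CR^{-1}\min\{\omega_j,\omega_{j+1}\}^{3/2}$. We also have $u_j\Delta u_j\le\frac12\Delta(u^2)_j$ and
\[
3u_j(w_j-w_{j-1})=u_ju_{j+1}(u_j+u_{j+1})-u_{j-1}u_j(u_{j-1}+u_j).
\]
It\^o's formula and a summation by parts give
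\[
dE\le C(R^{-1}E^{3/2}+R)\,ds+d\mathcal M,\qquad d\langle\mathcal M\rangle\le CE\,ds .
\]
Until $E$ reaches $R^{4/3}$, the drift contributes at most $CR^{5/4}$, and $\langle\mathcal M\rangle\le CR^{19/12}$. By the exponential martingale inequality, that level is reached before time $t$ with probability at most $\exp(-R^{13/12}/C)$. This proves (1).

For (2), the difference $\delta$ of the heights satisfies $|\delta_j|\le CR^2$ and
\[
|\dot\delta_j|\le CR^{2/3}\max_{|k-j|\le1}|\delta_k|\qquad\text{for }|j|\le R-1 .
\]
Iterating $p=\lfloor R/2\rfloor-2$ times gives $|\delta_j|\le CR^2(CR^{11/12})^p/p!\le e^{-R}$ for $|j|\le R/2$.
\end{proof}

Compare $h^m$ and $h^{m+1}$, with $R=\lfloor m/2\rfloor-2$. By the Borel-Cantelli lemma, $h^m$ converges almost surely, locally uniformly, to a solution of \eqref{eq:h}. This defines $\fh^{(n)}$.

For admissible data we may take $A=1/\gamma$ and $t=Tn$. With probability tending to one, the limit is then exponentially close to $h^N$ on $|j|\le N/8$. On $\Omega_n$, part (2) with $R=N/4$ shows that $h^N$ is in turn exponentially close, on the same set, to the tame solution of Section \ref{sec:mono}. Hence $\fh^{(n)}_{s,t}f_n-\Phi_{s,t}f_n\to0$ in probability, locally uniformly.

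\end{document}
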